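\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}[Cor]{Lemma}
\newtheorem{Prop}[Cor]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Cor]{Remark}

\def\Q{{\bf Q}} \def\Z{{\bf Z}} \def\R{{\bf R}} \def\C{{\bf C}}
\def\F{{\bf F}} \def\G{{\bf G}} \def\Qbar{\overline{\bf Q}}
\def\O{{\mathcal O}} \def\d{\,\mathrm d}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Effective Zilber-Pink for non-compact curves]{Effective
Zilber-Pink for non-compact curves in Hilbert modular and orthogonal
Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G18, 11G50, 11G10, 14J28}

\begin{abstract}
  We prove the Zilber-Pink conjecture, in effective form, for every
  non-compact Hodge generic curve over $\Qbar$ in a Hilbert modular
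  variety or in an orthogonal Shimura variety of dimension at least
  three. Nothing is assumed about the type of the degeneration. In
  particular, in the corresponding families of K3 surfaces the Picard
  number jumps by two or more only finitely often.

  The main step is a bound for the height of an unlikely point by a
  power of its degree. In place of period relations between values of
  G-functions we use Runge's method on many congruence covers at
  once. A point of large height would produce more pairwise
  independent events than its field has places to carry them.
\end{abstract}

\maketitle

\section{Introduction}

Binyamini and Masser \cite{BM} showed how to find the special points
on certain non-compact curves in Hilbert modular varieties. Here we
find all the unlikely intersections of such curves, in every
dimension, and we do the same in the Shimura varieties that
parametrize K3 surfaces.

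\subsection{The Zilber-Pink conjecture and effectivity}

Let $\mathcal X$ be a connected Shimura variety and $V$ an irreducible
closed curve in $\mathcal X$. One calls $V$ Hodge generic if it lies
in no proper special subvariety. We call a point \emph{unlikely} if it
lies on a special subvariety of codimension at least two. The
Zilber-Pink conjecture predicts that a Hodge generic curve has
finitely many unlikely points. Keeping only the special subvarieties
of dimension zero gives back Andr\'e-Oort.

For Andr\'e-Oort, both obstacles to effectivity discussed in \cite{BM}
have since been addressed. Binyamini \cite{B} made the point-counting
effective, and Landau-Siegel zeros are excluded in \cite{O1}. For
Zilber-Pink even finiteness is open in most cases. What is missing is
a lower bound for Galois orbits, and here class numbers give no
information.

\subsection{Statement of the main result}

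By an orthogonal Shimura variety of dimension $n$ we mean a connected
Shimura variety attached to a quadratic form of signature $(n,2)$ over
$\Q$.

\begin{Thm}\label{thm:main}
  Let $V$ be a Hodge generic curve in $\mathcal X$, defined over
  $\Qbar$. Suppose
  \begin{itemize}
  \item[(a)] $\mathcal X$ is a Hilbert modular variety of dimension
    $g\ge2$, or an orthogonal Shimura variety of dimension $n\ge3$,
  \item[(b)] $V$ is not compact.
  \end{itemize}
  Then $V$ has finitely many unlikely points, and they can be found
  effectively.
\end{Thm}

A finite cover $B$ of $V$ carries an abelian scheme $A$, namely the
tautological one or that of Kuga-Satake. For the purposes of
effectivity, $V$ is given by equations for $A\to B$ together with its
monodromy representation and the real multiplication or quadratic
lattice that defines $\mathcal X$. Condition (b) says that some local
monodromy is infinite. Theorem~\ref{thm:main} rests on the following
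estimate.

\begin{Thm}\label{thm:height}
  In the situation of Theorem~\ref{thm:main}, let $b\in B(\Qbar)$ be
  an unlikely point of degree $d$ and logarithmic height $h$. Then
  \[
    h\le cd^\kappa,\qquad {\rm Disc}(\End(A_b))\le cd^\kappa,
  \]
  where the discriminant is that of the Rosati form, $c$ and $\kappa$
  are effective and independent of $b$, and $\kappa$ depends only on
  $\dim\mathcal X$.
\end{Thm}

For $g\ge3$ a Hilbert modular variety has no special divisors, so
every jump of the endomorphism algebra is unlikely.

\begin{Cor}
  Let $A$ be an abelian variety of dimension $g\ge3$ over $\Qbar(B)$
  whose geometric endomorphism algebra is a totally real field $F$ of
  degree $g$. Suppose that $A$ does not have potentially good
  reduction everywhere. Then $\End(A_b)\otimes\Q=F$ for all $b$
  outside a finite set, which can be found effectively.
\end{Cor}

Next, the smallest special subvariety containing a non-compact curve
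in a Hilbert modular variety is, up to finite covers, the Hilbert
modular variety of a subfield. So Theorem~\ref{thm:main} contains the
main theorem of \cite{BM} without its parity and simplicity
conditions. The case $n=3$ gives effective Zilber-Pink for all
non-compact Hodge generic curves in ${\mathcal A}_2$, including those
that degenerate only with toric rank one. General $n$ gives the
following.

\begin{Cor}
  Consider a family of polarized K3 surfaces over a curve, defined
  over $\Qbar$, with geometric generic Picard number $\rho\le17$ and
  with infinite local monodromy somewhere. Suppose that the generic
  transcendental lattice has only scalar Hodge endomorphisms. Then
  only finitely many fibres have Picard number at least $\rho+2$.
\end{Cor}

Indeed the period curve is Hodge generic in an orthogonal Shimura
variety of dimension $20-\rho$, by Zarhin \cite{Z}. The condition on
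endomorphisms is automatic if $\rho$ is odd or if there is a
degeneration of type III. An example is any pencil of quartics
\[
  x_0x_1x_2x_3=tf(x_0,x_1,x_2,x_3)
\]
with $\rho\le17$, where $f$ has algebraic coefficients and meets the
edges of the coordinate tetrahedron in $24$ distinct points. One
cannot replace $\rho+2$ by $\rho+1$, since the fibres with a jump are
dense.

\begin{Rem}
  We do not treat compact curves or subvarieties of higher dimension.
  Nor does the method settle the case of curves in powers of the
  modular curve. There the Galois group may permute transitively the
  cusps that we need to tell apart.
\end{Rem}

\subsection{G-functions and comparison to earlier results}

Height bounds polynomial in the degree go back to Andr\'e
\cite[Ch.~X]{A1}, whose result is the one used in \cite{BM}. Daw and
Orr \cite{DO} extended his method to all unlikely endomorphisms on
Hodge generic curves in ${\mathcal A}_g$ with completely
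multiplicative degeneration, and deduced Zilber-Pink for such curves
in ${\mathcal A}_2$. Papas \cite{P1} and Urbanik \cite{U} allow some
other degenerations, for restricted kinds of special subvarieties.

Recent work dispenses with degeneration in some Shimura varieties of
dimension three. See \cite{O2} and its companion preprints for
${\mathcal A}_2$, and Papas \cite{P2} for $Y(1)^3$. In \cite{P2} the
G-functions are centred at one unlikely point, on which the constants
then depend.

The G-function method needs algebraic relations between periods. At a
cusp an unlikely fibre may supply only a single relation, and that one
may involve $2\pi i$. This is the situation for two new divisor
classes near a degeneration of type II. Our observation is that the
corresponding condition modulo a prime $\ell$ still singles out a
Galois-stable set of cusps on the cover of level $\ell$, and that this
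is enough.

The tool is Weil's decomposition theorem, in the form studied by
Sprind\v zuk, Bombieri \cite{Bo} and D\`ebes \cite{De}. Runge's method
was combined with isogeny estimates by Bilu and Parent \cite{BP}.
Congruence covers were used to study exceptional fibres of bounded
degree, ineffectively, in \cite{CT,EHK}.

\subsection{Overview of the proof}

The height of $b$ is the sum, over all places, of its proximity to one
point of degeneration. After normalization this is a probability
measure on the places. For a prime $\ell$, consider the event that a
lift of $b$ to level $\ell$ is close to one of the cusps singled out
above. If $h$ is large, the decomposition theorem shows that each
event has the expected probability and that the events are almost
pairwise independent.

A good finite place belongs to almost all of these events, which are
rare. So the measure is concentrated on $O(d)$ places of the field of
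$b$. But a probability space with $k$ points cannot carry $k+1$
non-trivial pairwise independent events. This proves
Theorem~\ref{thm:height}, and the Pila-Zannier strategy then gives
Theorem~\ref{thm:main}.

\subsection{Contents of this paper}

Section~\ref{sec:endo} attaches a small Hodge endomorphism to an
unlikely point and studies it modulo primes.
Section~\ref{sec:height} proves Theorem~\ref{thm:height}.
Section~\ref{sec:reduction} reduces Theorem~\ref{thm:main} to a
counting statement, which is proved in section~\ref{sec:counting}.

Throughout, $c$ and $\kappa$ denote effective positive constants which
may change from line to line. The first depends on the given data and
the second only on $\dim\mathcal X$.

\section{Endomorphism estimates}\label{sec:endo}

\subsection{Notation}

Write $H$ for the first integral homology of a base fibre of $A$.
\begin{itemize}
\item In the Hilbert case $H$ is a projective $\O_F$-module of rank
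  two. Put $\Lambda=H$ and $G={\rm Res}_{F/\Q}{\rm SL}_2$, and let
  $\G$ be the group generated by $G$ and the scalars.
\item In the orthogonal case $(\Lambda,\langle\ ,\ \rangle)$ is a
  lattice of signature $(n,2)$ and $H$ is its Clifford algebra. Put
  $G={\rm Spin}(\Lambda)$ and $\G={\rm GSpin}(\Lambda)$; see
  \cite{MP}.
\end{itemize}
In both cases $G$ is simply connected, and its Lie algebra
$\mathfrak g$ is simple over $\Q$.

Passing to finite covers or removing finitely many known points does
not affect our statements. So we take $B$ to be open in a smooth
projective curve $\overline B$ over a number field $K\subset\C$, and
$A$ to be pulled back from the canonical model for $\G$ with full
level three structure. Then the local monodromies are unipotent, and
all endomorphisms of $A_b$ are defined over $K(b)$ by \cite{Sb}. For
$\ell\ge c$ the Galois group of $K(b)$ acts on $A_b[\ell]$ through
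$\G(\F_\ell)$.

Let $\Gamma\subset G(\Q)$ be the monodromy group and $\Gamma_m$ its
image in $\Aut(H/mH)$. As $V$ is Hodge generic, $\Gamma$ is
Zariski-dense in $G$ by \cite{A2}. Strong approximation, in the
effective form of \cite[Appendix~A]{SV}, and Goursat's lemma give
\begin{equation}\label{eq:sa}
  \Gamma_\ell=G(\F_\ell),\qquad
  \Gamma_{\ell\ell'}=G(\F_\ell)\times G(\F_{\ell'})
\end{equation}
for distinct primes $\ell,\ell'\ge c$.

By (b) we may fix $P\in\overline B(K)$ with local monodromy $1+N$ on
$H$, where $0\ne N\in\mathfrak g$ and $N^2=0$. The shape of $N$ is
well known. In the Hilbert case
\[
  N=a\,\psi(\cdot,u)u,
\]
where $a\in F^*$, $u\ne0$ and $\psi$ is an alternating $F$-bilinear
form. In the orthogonal case $N$ acts on $\Lambda_\Q$ as
\[
  u\wedge w=\langle w,\cdot\rangle u-\langle u,\cdot\rangle w,
  \qquad \langle u,u\rangle=\langle u,w\rangle=0,
\]
with $u,w$ independent. We then write $I(N)$ for the radical of the
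plane spanned by $u,w$. It is the whole plane if $w$ is isotropic
(type II), and the line through $u$ otherwise (type III).

Fix $x\in K(\overline B)$ whose only zero is $P$, and shrink $B$ so
that $x$ is finite \'etale from $B$ onto an open subset of the affine
line. For $b\in B(\Qbar)$ put
\[
  \xi=x(b),\qquad h=\max\{1,h(\xi)\},\qquad d=[K(b):\Q].
\]
Finally cover $B(\C)$ by finitely many charts. Each is a relatively
compact disc, or a sector in a small disc about a point of
$\overline B\setminus B$. A fixed path to each chart identifies
$H_1(A_b,\Z)$ with $H$ for all $b$ in that chart.

\subsection{A small Hodge endomorphism}

The endomorphism estimates of Masser and W\"ustholz
\cite[pp.~642, 650]{MW} bound the Rosati discriminant of a polarized
abelian variety effectively by a power of its Faltings height, the
degree of its field and the degree of its polarization. The Faltings
height of $A_b$ is at most $ch$, so
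\begin{equation}\label{eq:mw}
  {\rm Disc}(\End(A_b))\le c(dh)^\kappa.
\end{equation}

\begin{Lem}\label{lem:basis}
  The ring $\End(A_b)$ has a $\Z$-basis whose matrices on $H$ have
  entries at most $c(dh)^\kappa$.
\end{Lem}

\begin{proof}
  The Rosati form is positive definite with bounded denominators. By
  \eqref{eq:mw} and Minkowski there is a basis with Rosati norms at
  most $c(dh)^\kappa$. The Rosati norm is the Hilbert-Schmidt norm
  attached to the Hodge norm on $H_\R$. On a disc the Hodge norm is
  comparable to a fixed norm. On a sector with algebraic local
  coordinate $t$ the two differ by a factor at most $c|\log|t||$, and
  $|\log|t(b)||\le cdh$ by Liouville's inequality.
\end{proof}

Let $\check D$ be the compact dual. In the Hilbert case it is
$({\bf P}_1)^g$, whose points we view as sums of $g$ lines, one in
each eigenplane of $F$ on $H_\C$. In the orthogonal case it is the
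quadric of isotropic lines in $\Lambda_\C$. For a tuple $\bf e$ of
endomorphisms of $\Lambda_\C$, let $Z({\bf e})\subset\check D$ consist
of the subspaces stable under $\bf e$.

\begin{Lem}\label{lem:witness}
  Let $b$ be unlikely. There is a tuple $\bf e$ of Hodge endomorphisms
  of $\Lambda$ at $b$, with entries at most $c(dh)^\kappa$, of one of
  the following kinds.
  \begin{itemize}
  \item[(H1)] A single $F$-linear $e$ with $F$-trace zero and non-zero
    determinant.
  \item[(H2)] A basis of $R=\End(A_b)$, where $R_\Q\ne F$ is a simple
    algebra in which $F$ is maximal commutative.
  \item[(O1)] A single antisymmetric $e\ne0$.
  \item[(O2)] A single symmetric $e$ acting by different scalars on
    two non-degenerate subspaces of $\Lambda_\C$ of dimension at least
    three. In particular $n\ge4$.
  \end{itemize}
  The set $Z({\bf e})$ has codimension at least two. For $\ell\ge c$,
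  an element of $\G(\F_\ell)$ that commutes with $\End(A_b)$ on
  $H/\ell H$ also commutes with $\bf e$ on $\Lambda/\ell\Lambda$.
\end{Lem}

\begin{proof}
  In each case we obtain $\bf e$ from the basis of
  Lemma~\ref{lem:basis} by applying $\G$-equivariant linear or
  bilinear maps from a fixed finite list and clearing a fixed
  denominator. This gives the bound on the entries and the last
  assertion.

  Consider the Hilbert case. If $A_b$ has CM, then
  $\mathfrak g=\mathfrak{sl}_2(F)$ contains a non-zero Hodge class. So
  some basis element has non-zero projection $e$ to $\mathfrak g$.
  This $e$ commutes with the complex structure, so it is not
  nilpotent, and we have (H1). The set $Z(e)$ is finite.

  Otherwise the derived Mumford-Tate Lie algebra is non-zero. Being
  defined over $\Q$, it surjects over $\C$ onto each factor of
  $\mathfrak{sl}_2^g$. By Goursat's lemma it is a product of $k$
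  diagonally embedded copies of $\mathfrak{sl}_2$. Here $k$ is the
  dimension of the smallest special subvariety through $b$, so
  $k\le g-2$. The connected centre of the Mumford-Tate group consists
  of scalars. Thus $R_\C$ is the commutant of this Lie algebra, a
  product of $k$ matrix algebras with $F\otimes\C$ as diagonal. The
  centre of $R_\Q$ lies in $F$ and is therefore a field. We have (H2),
  and $Z({\bf e})\cong({\bf P}_1)^k$.

  In the orthogonal case write $\Lambda_\Q=W\oplus T$, where $W$ is
  the space of Hodge classes and $T=W^\perp$. By Zarhin \cite{Z} the
  Hodge endomorphisms of $T$ form a totally real or CM field $E$, on
  which the adjoint is complex conjugation. The Hodge group is the
  special orthogonal or the unitary group of $T$ over $E$. As $b$ is
  unlikely, either $\dim W\ge2$ or $E\ne\Q$.

  Each $\bigwedge^k\Lambda_\Q$ is a direct summand of $\End(H_\Q)$
  through Clifford multiplication. Its Hodge classes are therefore
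  spanned by the projections of our basis. If $\dim W\ge2$ or $E$ is
  CM, there is a non-zero Hodge class in $\bigwedge^2\Lambda_\Q$, and
  we get (O1).

  There remains $\dim W\le1$ with $E\ne\Q$ totally real. All Hodge
  endomorphisms of $\Lambda_\Q$ are then symmetric. Also
  $k=\dim_ET\ge3$, since otherwise the Hodge group is commutative and
  $E$ is CM. The $E$-line $\bigwedge_E^kT\subset\bigwedge^k\Lambda_\Q$
  consists of Hodge classes. For $f,f'\in\bigwedge^k\Lambda_\Q$ define
  $e_{f,f'}$ by contraction:
  \[
    \langle e_{f,f'}w_1,w_2\rangle
    =\langle\iota_{w_1}f,\iota_{w_2}f'\rangle.
  \]
  If $\omega$ spans $\bigwedge_E^kT$ and $\alpha\in E$, then
  $e_{\alpha\omega,\omega}$ acts on $T$ as $\alpha\delta$ for a fixed
  $\delta\in E^*$. By bilinearity, two of our spanning Hodge classes
  give an $e=e_{f,f'}$ whose restriction to $T$ lies in
  $E\setminus\Q$. This is (O2).

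  In (O1) and (O2) every eigenspace of $e$ has codimension at least
  two. Such a subspace either is not totally isotropic, or has
  dimension at most $\lfloor n/2\rfloor+1\le n-1$. Either way it meets
  the quadric in dimension at most $n-2$.
\end{proof}

\subsection{Distinguished nilpotents}

Fix an unlikely $b$, a chart containing it, and $\bf e$ as above. Let
$\ell\ge c$ be prime and let $N'$ be a non-zero multiple of a
$\G(\F_\ell)$-conjugate of $N$. We call $N'$ \emph{distinguished} if,
on $\Lambda/\ell\Lambda$,
\begin{itemize}
\item $\tr(eN')=0$, in cases (H1) and (O1);
\item the image of $N'$ is stable under $R$, in case (H2);
\item the form $\langle e\,\cdot,\cdot\rangle$ is degenerate on
  $I(N')$, in case (O2).
\end{itemize}
This property is unchanged by scaling $N'$, or by conjugating it by an
element of $\G(\F_\ell)$ that commutes with $\bf e$. It holds whenever
$N'$ itself commutes with $\bf e$. Indeed in the three respective
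situations $eN'$ is then nilpotent, $R$ preserves the image of $N'$,
and $e$ preserves the totally isotropic space $I(N')$.

Let $p_\ell$ be the proportion of $\gamma\in G(\F_\ell)$ for which
$N_\gamma=\gamma N\gamma^{-1}$ is distinguished.

\begin{Lem}\label{lem:proportion}
  There is a positive integer $\Delta\le c(dh)^\kappa$ such that
  \[
    \ell^{-\kappa}\le p_\ell\le\min\{1/2,\ c/\ell\}
  \]
  for every prime $\ell\nmid\Delta$.
\end{Lem}

\begin{proof}
  We include in $\Delta$ all primes below a suitable $c$, so that
  every earlier condition $\ell\ge c$ holds.

  \emph{The upper bound.} The distinguished $\gamma$ are zeros of a
  regular function $\varphi$ on $G$, of bounded degree and with
  integer coefficients at most $c(dh)^\kappa$. We check that $\varphi$
  can be chosen non-zero in characteristic zero.

  In (H1) and (O1) take $\tr(eN_\gamma)$. It is non-zero because the
  conjugates of $N$ span $\mathfrak g$.

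  In (H2) take a suitable entry of $N_\gamma fN_\gamma$, where $f$ is
  a basis element outside $F$. If all entries vanished identically,
  $f$ would preserve every point of $\check D$. It would then be
  scalar on each eigenplane of $F$, and so lie in $F$.

  In (O2) take the Gram determinant of
  $\langle e\,\cdot,\cdot\rangle$ on the image under $\gamma$ of a
  basis of $I(N)$. Choose orthonormal pairs $w_1,w_2$ and $w_1',w_2'$
  in the two given subspaces. The vectors $w_j+iw_j'$ with
  $j\le\dim I(N)$ span a $G(\C)$-translate of $I(N)$ on which the form
  is non-degenerate.

  As $\Gamma$ is Zariski-dense, it has a fixed computable finite
  subset on which no non-zero function of this degree vanishes
  identically. We include in $\Delta$ a non-zero value of $\varphi$ on
  that subset. Then $\varphi$ remains non-zero on the geometrically
  irreducible variety $G_{\F_\ell}$, and $p_\ell\le c/\ell\le1/2$.

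  \emph{The lower bound.} It suffices to find one distinguished
  conjugate. In the Hilbert case $G(\F_\ell)$ is transitive on the
  unimodular vectors of the $\O_F/\ell$-module $H/\ell H$.

  In (H1) include $\det e$ in $\Delta$. We need a unimodular zero $u'$
  of the quadratic form ${\rm Tr}_{F/\Q}(a\psi(eu',u'))$. This form is
  non-degenerate in $2g\ge4$ variables, so it has at least
  $\ell^{2g-1}-\ell^g$ zeros. At most $g\ell^{2g-2}$ vectors fail to
  be unimodular, so $u'$ exists.

  In (H2) include the discriminant of the trace form on $R$. Then
  $R/\ell$ is semisimple, so
  $R\otimes\Z_\ell\cong M_k(\O_{F'}\otimes\Z_\ell)$, where $F'$ is the
  centre of $R_\Q$ and $k=[F:F']$. Hence $H/\ell H$ is the sum of two
  isomorphic $R$-modules. Each is free of rank one over $\O_F/\ell$,
  and so is the image of a conjugate of $N$.

  In the orthogonal case we use two standard facts over $\F_\ell$.
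  First, by Chevalley-Warning a quadratic form in at least three
  variables, or a pair of them in at least five, has a non-trivial
  zero. Second, the spin group is transitive on isotropic lines in
  dimension at least three, and on totally isotropic planes in
  dimension at least five.

  For (O1) and type III, choose an isotropic $u'\ne0$ orthogonal to
  $w$ and $ew$; this is possible as $n\ge3$. The spin group of
  $w^\perp$ moves $N$ to a multiple of $u'\wedge w$, and
  $\tr(e\circ(u'\wedge w))=2\langle eu',w\rangle=0$.

  For (O1) and type II, choose $u'\ne0$ with $u'$ and $eu'$ both
  isotropic. They are orthogonal, so they lie in a totally isotropic
  plane, with basis $u',w'$ say. Then $u'\wedge w'$ is distinguished.

  For (O2), choose $u'\ne0$ with
  $\langle u',u'\rangle=\langle eu',u'\rangle=0$. In type III we move
  $I(N)$ to the line through $u'$. In type II note that
  $\{u',eu'\}^\perp/\F_\ell u'$ has dimension at least $n-1\ge3$, so
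  it contains a non-zero isotropic class $w'$. We move $I(N)$ to the
  plane spanned by $u',w'$.
\end{proof}

\section{Effectively bounding the height}\label{sec:height}

\subsection{Closeness to cusps}

Let $X_m$ be the smooth projective curve over $\Qbar$ with function
field $\Qbar(B)(A[m])$. It is a Galois cover of $\overline B$ with
group $\Gamma_m$. The function $x$ has degree $D\le cm^\kappa$ on
$X_m$. Its zeros are the points above $P$, which we call
\emph{cusps}. They all have the same multiplicity $r$, so there are
$D/r$ of them. Let $\O_m$ be the ring of functions on $X_m$ that are
regular away from the poles of $x$. At a cusp $Q$ each $f\in\O_m$ has
an expansion $f_Q(t)\in\Qbar[[t]]$ with $t^r=x$.

Let $z\in X_m(\Qbar)$ lie above $b$, and let $v$ be a place of
$\Qbar$. We say that $z$ is \emph{$v$-close} to $Q$ if there is $\tau$
with $\tau^r=\xi$ such that, for every $f\in\O_m$, the series
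$f_Q(\tau)$ converges $v$-adically (absolutely, if $v$ is archimedean)
to $f(z)$.

Suppose that all expansions at one cusp converge at $\tau$. By the
action of $\Gamma_m$ the same holds at every cusp. The $D$ values
$f_Q(\tau)$, for all $Q$ and all $r$-th roots $\tau$ of $\xi$, are the
roots of the characteristic polynomial of $f$ at $x=\xi$. Since $x$ is
unramified above $\xi$, the pairs $(Q,\tau)$ correspond bijectively to
the points above $\xi$. So in this situation $z$ is $v$-close to
exactly one cusp. Closeness is preserved by the maps $X_m\to X_{m'}$
for $m'\mid m$.

The point $z$ identifies $\Gamma_m$ with a subgroup of
$\Aut(A_b[m])$. If $z$ is $v$-close to $Q$, let
\[
  J_{m,v}\subset\Aut(A_b[m])
\]
be the image of the stabilizer of $Q$. Moving $z$ by an element of
$\Gamma_m$ moves $Q$ by the same element, so $J_{m,v}$ does not depend
on $z$. As $A$, $x$ and $b$ are defined over $K(b)$, transport of
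structure gives
\begin{equation}\label{eq:galois}
  J_{m,\sigma v}=\sigma J_{m,v}\sigma^{-1}
  \qquad\text{for }\sigma\in{\rm Gal}(\Qbar/K(b)),
\end{equation}
one side being defined exactly when the other is.

\begin{Lem}\label{lem:good}
  There is an effective finite set $\Sigma\ni\infty$ of places of
  $\Q$, independent of $b$ and $\ell$, with the following property. If
  $v$ does not lie above $\Sigma\cup\{\ell\}$ and $|\xi|_v<1$, then
  $J_{\ell,v}$ is defined and commutes with $\End(A_b)$.
\end{Lem}

\begin{proof}
  Choose $\Sigma$ so that the following hold away from it. The curve
  $\overline B$ has a smooth model on which the boundary is \'etale,
  and $A$ extends to an abelian scheme over the complement. The
  function $x$ extends to a morphism with divisor of zeros $r_1P$, and
  $r_1$ is invertible.

  Let $\O$ be the completed maximal unramified extension of the ring
  of integers of $K_v$. The completed local ring of the model over
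  $\O$ at the reduction of $P$ is $\O[[t]]$, with $t^{r_1}=x$. The
  point $b$ has the same reduction as $P$.

  The \'etale covers $A[\ell^k]$ of ${\rm Spec}\,\O[[t]][1/t]$ have
  $\ell$-power ramification along $t=0$, because the monodromy is
  unipotent. By Abhyankar's lemma and purity they become constant on
  adjoining the $\ell$-power roots of $t$. The Galois group
  $\Z_\ell(1)$ of this extension acts on the Tate module by
  $s\mapsto1+sN'$, where $N'$ is the logarithm of the local monodromy.

  Now substitute a compatible system of roots of $t(b)$. This
  identifies the Tate module with that of $A_b$. It also shows that a
  lift of $b$ to $X_\ell$ is $v$-close to a cusp, and that
  $J_{\ell,v}$ is generated by $1+N'$. Since $0<|t(b)|_v<1$, the
  inertia group of $v$ over $K(b)$ moves these roots through an open
  subgroup of $\Z_\ell(1)$. So $1+sN'$ commutes with $\End(A_b)$ for
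  some $s\ne0$, and hence $N'$ does.
\end{proof}

\subsection{The decomposition theorem}

We write $\int\cdots\d v$ for the sum over the places of a large
number field $K'$, with the weights $[K'_v:\Q_v]/[K':\Q]$. Thus
$h(\xi)=\int\log^+|\xi^{-1}|_v\d v$. We need Weil's decomposition
theorem on $X_m$ with an error polynomial in $m$, and we include the
proof. Heights of polynomials are logarithmic.

\begin{Lem}\label{lem:model}
  There is $y\in\O_m$ generating $\Qbar(X_m)$ over $\Qbar(x)$ whose
  monic minimal polynomial $\Phi(x,Y)$ has degree and height at most
  $cm^\kappa$.
\end{Lem}

\begin{proof}
  Embed $A$ in a projective space over $B$ by a symmetric line bundle.
  By the Silverman-Tate estimate \cite{Sm}, a torsion point in a fibre
  above $x=\eta$ has projective height at most $c(1+h(\eta))$. In
  particular the points of a basis of $A[m]$ define maps from $X_m$ to
  projective space of degree at most $cD$.

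  Their coordinate ratios, with a fixed generator of $\Qbar(B)$,
  generate $\Qbar(X_m)$ over $\Qbar(x)$. Some linear combination $y_0$
  of these functions, with integer coefficients at most $D^2$, is a
  primitive element. For all but $cD$ values of $\eta$, every value of
  $y_0$ above $x=\eta$ has height at most $c(h(\eta)+\log2D)$.

  The coefficients of the minimal polynomial of $y_0$ are thus
  rational functions of $x$ whose values at these $\eta$ have height
  at most $cD(h(\eta)+\log2D)$. Letting $h(\eta)\to\infty$ bounds
  their degrees by $cD$. Interpolation at integers $\eta\le cD$ then
  bounds their heights by $cD^\kappa$. Take for $y$ the product of
  $y_0$ and their denominators.
\end{proof}

\begin{Prop}\label{prop:weil}
  Let $S$ be a set of cusps of $X_m$, making up a proportion $p$ of
  all the cusps. Let $\lambda_S$ be the integral of
  $\log^+|\xi^{-1}|_v$ over the places at which $z$ is close to a cusp
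  in $S$. Then for $0<\epsilon<1$,
  \[
    |\lambda_S-p\,h(\xi)|\le\epsilon h(\xi)+c(m/\epsilon)^\kappa.
  \]
\end{Prop}

\begin{proof}
  In this proof $\Omega$ denotes any quantity of the form
  $c(m/\epsilon)^\kappa$. The quantitative Eisenstein theorem
  \cite{BB} and Lemma~\ref{lem:model} give numbers $0<\rho_v\le1$,
  almost all equal to $1$, with $\int\log\rho_v^{-1}\d v\le\Omega$,
  such that the coefficient of $t^k$ in every $y_Q$ has $v$-adic
  absolute value at most $\rho_v^{-k-1}$. We may also assume that
  $\rho_v\le1/4$ at archimedean places, and that
  $\rho_v\le|\alpha|_v$ for each non-zero root $\alpha$ of the
  discriminant of $\Phi$ in $Y$.

  Call $v$ deep if $|\xi|_v<\rho_v^{2r}$. The other places contribute
  at most $\Omega$ to $h(\xi)$. Every element of $\O_m$ is a
  polynomial in $x,y$ divided by the discriminant. So at a deep place
  all expansions converge, and $z$ is close to exactly one cusp. Hence
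  \begin{equation}\label{eq:total}
    \sum_Q\lambda_Q\ge h(\xi)-\Omega.
  \end{equation}

  Fix $Q$ and put $M=\lceil D\deg_x\Phi/\epsilon\rceil$. There is a
  non-zero polynomial $\Psi(x,Y)$, of degree at most $M$ in $x$ and
  less than $D$ in $Y$, such that
  \[
    \Psi(t^r,y_Q(t))=O(t^{DM}).
  \]
  Indeed this imposes $DM$ linear conditions on $D(M+1)$ unknowns. By
  Cramer's rule we may take $\Psi$ of height at most $\Omega$. Put
  $\beta=\Psi(\xi,y(z))$. If $\beta=0$, then $\xi$ is a root of the
  non-zero resultant of $\Phi$ and $\Psi$. In that case
  $h(\xi)\le\Omega$ and there is nothing to prove.

  Suppose $\beta\ne0$. There are $C_v\ge1$ with
  $\int\log C_v\d v\le\Omega$ such that
  \begin{align*}
    |\beta|_v&\le C_v\max\{1,|\xi|_v\}^{M+D\deg_x\Phi}
      &&\text{for all $v$},\\
    |\beta|_v&\le C_v|\xi|_v^{DM/r}
      &&\text{if $v$ is deep and $z$ is $v$-close to $Q$}.
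  \end{align*}
  The first bound holds because $\Phi$ is monic. For the second, the
  coefficient of $t^k$ in $y_Q^j$ with $j<D$ is at most
  $\rho_v^{-k-D}$, with an extra factor $2^{k+D}$ at archimedean
  places. We sum the series for $\beta$ from $k=DM$ on, using
  $|\tau|_v<\rho_v^2$.

  The product formula now gives
  \[
    \lambda_Q\le\frac rD(1+\epsilon)h(\xi)+\Omega.
  \]
  Summing over $S$ gives the upper bound for $\lambda_S$. Summing over
  its complement and using \eqref{eq:total} gives the lower bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:height}}

Let $b$ be unlikely. We may suppose $h>1$, so that
\[
  \d\mu=h^{-1}\log^+|\xi^{-1}|_v\d v
\]
is a probability measure on the places. Take $\Delta$ from
Lemma~\ref{lem:proportion}. For a prime $\ell\nmid\Delta$, let
$E_\ell$ be the set of $v$ for which $J_{\ell,v}$ is defined and is
generated by $1+N'$ with $N'$ distinguished. The Galois group of
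$K(b)$ commutes with $\bf e$ modulo $\ell$, by
Lemma~\ref{lem:witness}. So by \eqref{eq:galois}, \emph{whether $v$
lies in $E_\ell$ depends only on its restriction to $K(b)$}.

Let $k\le cd$ be the number of places of $K(b)$ above $\Sigma$, and
let $\ell_0,\dots,\ell_k$ be the first $k+1$ primes not dividing
$\Delta$. Write $p_j=p_{\ell_j}$ and put
\[
  \epsilon=\frac{\min_jp_j}{100(k+1)}.
\]
By Lemma~\ref{lem:proportion} we can also choose distinct primes
$q,q'\nmid\Delta$ with $p_q,p_{q'}\le\epsilon$. As $\Delta$ has at
most $c(d+\log h)$ prime factors, all these primes and $1/\epsilon$
can be taken at most $c(d+\log h)^\kappa$.

We use Proposition~\ref{prop:weil} at the levels $q$, $q'$, $\ell_j$
and $\ell_i\ell_j$ for $i\ne j$. Suppose that at each of them the term
$c(m/\epsilon)^\kappa$ is at most $\epsilon h$. We will derive a
contradiction.

The stabilizers of the cusps run equally often through the conjugates
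of the group generated by $1+N$. So for each of our primes
\begin{equation}\label{eq:one}
  |\mu(E_\ell)-p_\ell|\le2\epsilon.
\end{equation}
By \eqref{eq:sa}, the cusps of level $\ell_i\ell_j$ that are
distinguished at both primes make up a proportion $p_ip_j$. The places
at which the lift of $b$ is close to no cusp of that level have
measure at most $2\epsilon$. Thus
\begin{equation}\label{eq:two}
  |\mu(E_{\ell_i}\cap E_{\ell_j})-p_ip_j|\le4\epsilon
  \qquad(i\ne j).
\end{equation}
By Lemmas~\ref{lem:good} and~\ref{lem:witness}, every place not above
$\Sigma$ with $|\xi|_v<1$ lies in $E_q\cup E_{q'}$. By \eqref{eq:one}
these places have total measure at most $6\epsilon$.

Let $\chi_j$ be the indicator function of $E_{\ell_j}$ minus $p_j$,
and put
\[
  a_{ij}=\int_{v\text{ above }\Sigma}\chi_i\chi_j\d\mu
  \qquad(0\le i,j\le k).
\]
The last three estimates give
\[
  |a_{ij}|\le12\epsilon\quad(i\ne j),\qquad
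  a_{jj}\ge p_j(1-p_j)-12\epsilon>12k\epsilon.
\]
So the matrix $(a_{ij})$ is strictly diagonally dominant, and has rank
$k+1$. But it is the Gram matrix of functions on a set of $k$ points,
namely the places of $K(b)$ above $\Sigma$. This is the required
contradiction.

It follows that $h\le c(d+\log h)^\kappa$, and hence
$h\le cd^\kappa$. The bound for the discriminant follows from
\eqref{eq:mw}.\qed

\section{Reduction to point-counting}\label{sec:reduction}

Let $U$ be one of our charts and $\pi\colon U\to\check D$ the period
map. We pad the tuples $\bf e$ with zeros to a fixed length, and
regard real tuples as points of a fixed $\R^s$. Put
\[
  Y=\{({\bf e},b)\in\R^s\times U:\
  \pi(b)\in Z({\bf e}),\ \dim Z({\bf e})\le\dim\check D-2\}.
\]

\begin{Prop}\label{prop:count}
  For every $\epsilon>0$ there is an effective $c(\epsilon)$ with the
  following property. For $\Theta\ge1$, at most
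  $c(\epsilon)\Theta^\epsilon$ points $b\in U$ satisfy
  $({\bf e},b)\in Y$ for some integral $\bf e$ with entries at most
  $\Theta$.
\end{Prop}

Let us deduce Theorem~\ref{thm:main}. Special subvarieties are defined
over $\Qbar$ and are permuted by Galois. So an unlikely point $b$ is
algebraic, and its $d/[K:\Q]$ conjugates over $K$ are unlikely as
well. Each conjugate lies in one of the charts. By
Lemma~\ref{lem:witness} and Theorem~\ref{thm:height} it is counted in
Proposition~\ref{prop:count} with $\Theta=cd^\kappa$.

Taking $\epsilon=1/(2\kappa)$ gives $d\le cd^{1/2}$, which bounds $d$.
Theorem~\ref{thm:height} then bounds $h$, so $b$ belongs to a
computable finite list. For each point on the list, \eqref{eq:mw}
allows one to compute $\End(A_b)$ with its action on $H$. The
classification in the proof of Lemma~\ref{lem:witness} then decides
whether the point is unlikely.

\section{Effective Pila-Wilkie counting}\label{sec:counting}

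\subsection{Log-Noetherian functions}

We use the following results of Binyamini \cite{B}, the last of which
extends \cite{BJST}. Sets definable in the o-minimal structure
$\R_{\rm LN,exp}$ have a \emph{format}, and the size and format of a
cell decomposition are effectively bounded in terms of it. The
rational points of height at most $\Theta$ in a definable set lie in
at most $c(\epsilon)\Theta^\epsilon$ blocks contained in that set,
with $c(\epsilon)$ effective in terms of $\epsilon$ and the format.
Here a block is a connected definable set that coincides, near each of
its points, with a smooth semialgebraic set.

The set $Y$ is definable, and its format can be bounded effectively.
To see this, write the Gauss-Manin system on a small chart as
$tX'=\Xi(t)X$. Here $\Xi$ is algebraic and holomorphic and $\Xi(0)$ is
nilpotent. There is a fundamental solution $X_0(t)t^{\Xi(0)}$, where
\[
  tX_0'=\Xi X_0-X_0\,\Xi(0),\qquad X_0(0)=1.
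\]
The entries of $X_0$ are log-Noetherian, and majorizing the series
bounds their format. The map $\pi$ is obtained from this solution and
a constant matrix of periods, which can be estimated numerically. The
remaining conditions defining $Y$ are semialgebraic.

\subsection{Proof of Proposition~\ref{prop:count}}

We count the points $b$ through their parameters $\bf e$, as in
Habegger and Pila \cite{HP}. The only functional transcendence needed
is that $\pi(U)$ is Zariski-dense in $\check D$. This holds because,
by analytic continuation, its closure is stable under $\Gamma$ and
hence under $G(\C)$. Consequently the preimage under $\pi$ of a proper
subvariety of $\check D$ is discrete in $U$.

In particular the fibres of $Y\to\R^s$ are discrete, and so finite. By
cell decomposition $Y$ is a union of at most $c$ graphs of continuous
definable maps $\theta\colon C\to U$, where the $C\subset\R^s$ are
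cells of bounded format. By the counting theorem it suffices to show
that $\theta$ is constant on every block in $C$.

Otherwise $\theta$ is non-constant on some semialgebraic arc in $C$.
Let $C'\subset\C^s$ be the Zariski closure of the arc, an algebraic
curve. Take the union of the sets $Z({\bf e})$ over those
${\bf e}\in C'$ for which $\dim Z({\bf e})\le\dim\check D-2$. This
union is constructible of dimension at most $\dim\check D-1$, so its
preimage under $\pi$ is discrete. But that preimage contains the image
of the arc under $\theta$, which is connected and has more than one
point. This contradiction proves the proposition, and with it
Theorem~\ref{thm:main}.\qed

\end{document}
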